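\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CA}{$C^*$-algebra}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Ft}{\mathbb F_2}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cG}{\mathcal G}
\newcommand{\LBD}{\mathcal{LBD}}
\newcommand{\hS}{\widehat S}
\newcommand{\tK}{\widetilde K}
\newcommand{\tB}{\widetilde B}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\TR}{TR}
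\newcommand{\ev}{\mathrm{ev}}

\begin{document}

\title[Simple AH-algebras of real rank zero]
{Nonclassification of simple $C^*$-algebras of real rank zero and exotic noncommutative tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lin classified the unital simple locally subhomogeneous \CA s of tracial rank zero by their ordered $K$-theory. We prove that tracial rank zero cannot be weakened to real rank zero for any value of the invariant, except that of a matrix algebra. For every infinite-dimensional algebra $C$ in Lin's class there is a unital simple AH-algebra of real rank zero which has the Elliott invariant of $C$ and is not stably isomorphic to $C$. This applies to all UHF algebras and all simple noncommutative tori. It also shows that a simple AH-algebra of real rank zero need not have slow dimension growth or stable rank one.
\end{abstract}

\maketitle

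\section*{Introduction}

Elliott's classification program began with \CA s of real rank zero, for which the proposed invariant is the scaled ordered $K$-theory
\[
(K_0(A),K_0(A)_+,[1_A],K_1(A)).
\]
Elliott and Gong \cite{EG} showed that it classifies the simple AH-algebras of real rank zero and slow dimension growth. Lin \cite[Theorem 3.9]{L1} extended this to the unital separable simple algebras in $\LBD$ which satisfy the UCT and have tracial rank zero, $\TR(A)=0$. Here $\LBD$ is the class of \CA s locally approximated by subhomogeneous subalgebras.

Two parts of Lin's hypothesis are now well understood. Local subhomogeneity can be replaced by nuclearity \cite{L2}. If traces are added to the invariant, tracial rank zero can be replaced by $\mathcal Z$-stability (see \cite{GLN,CGSTW}), and hence by strict comparison \cite{OAI,Th,EHSSTW}. Together with \cite{W,NW}, these results show that a unital separable simple algebra of real rank zero in $\LBD$ has tracial rank zero exactly when it has stable rank one and weakly unperforated $K_0$. For AH-algebras this goes back to \cite{L3}.

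All these theorems assume some comparison property which is not read off from the invariant. The strongest form of Lin's theorem would assume only real rank zero, or real rank zero and a condition on the invariant such as weak unperforation. The counterexamples of Villadsen, R{\o}rdam and Toms \cite{V1,V2,R,To} do not have real rank zero. Very recently An, Gong and Liu found simple nuclear algebras of real rank zero which are not $\mathcal Z$-stable. One is approximately subhomogeneous and has stable rank one, but its $K_0$ is not weakly unperforated \cite[Theorem A]{AGL1}, so the invariant does distinguish it from the algebras of \cite{L1}. Another is not stably finite \cite[Theorem B]{AGL1}. A third has stable rank two and is built from algebras which are not of type I \cite{AGL2}.

We disprove the strong form of Lin's theorem, for every invariant at once. Given an infinite-dimensional algebra $C$ covered by that theorem, we construct a unital simple AH-algebra $A$ of real rank zero with the same scaled ordered $K$-theory, and a projection $\eta$ over $A$, such that
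\[
[\eta]>[1_A]\ \text{ in }K_0(A)\qquad\text{but}\qquad 1_A\not\precsim\eta .
\]
Thus $A\not\cong C$ (Theorem \ref{main}). As far as we know, it was open whether two nonisomorphic simple algebras of real rank zero in $\LBD$ can have the same invariant. The same is true of the question whether every simple AH-algebra of real rank zero has slow dimension growth (compare \cite{BDR,L3}).

The usual way to prove $1\not\precsim\eta$ is to exhibit a nonzero Euler class at every stage of an inductive system. This is impossible here, since $[\eta]\ge[1]$ forces that class to vanish. We preserve a finer property: the sphere bundle of $\eta$ has no section even after fibrewise $2$-completion. By the Sullivan conjecture and a theorem of McGibbon, this property survives the addition of summands twisted by certain \emph{stably trivial} bundles, and such summands let us prescribe $K$-theory. The idea of making a summand harmless by twisting it is Villadsen's \cite{V2}.

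The main difficulty is real rank zero. We express the obstruction as a mod $2$ Euler class on a space of states, where the dimension of the fibre is allowed to jump. Convexity of the state space and Steenrod's squaring construction show that this class survives when an approximate spectral projection is freely adjoined. The Sullivan conjecture then brings us back to a homogeneous algebra. This method is different from those of \cite{AGL1,AGL2}, whose results we do not use.

Section 1 introduces the two forms of the obstruction and compares them. Section 2 deals with adjoining projections. Section 3 contains the inductive construction, the main theorem, and the applications to crossed products and noncommutative tori.

\section{Sections of vector bundles and Euler classes}

This section supplies three tools, Lemmas \ref{twist}, \ref{bridge} and \ref{borel}. A \emph{complex} means a compact polyhedron. Vector bundles are complex and Hermitian, and $\End(E)$ is the \CA\ of endomorphisms of $E$. Chains and cohomology have coefficients in $\Ft$, and $H_c^*$ is sheaf (\v Cech) cohomology with compact supports. Dimensions of Hilbert spaces and ranks are complex. Dimensions of manifolds, and of the spaces $F$ of sections below, are real.

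\begin{definition}\label{adic}
A space is \emph{$2$-finite} if it has finitely many components and finitely many nonzero homotopy groups, all finite $2$-groups. For a Hilbert space $V$ with $2\le\dim V<\infty$, let $\hS(V)$ be the Bousfield--Kan $\Ft$-completion of its unit sphere $S(V)$. The map $S(V)\to\hS(V)$ is an isomorphism on mod $2$ homology. Truncating the stages of the Bousfield--Kan tower expresses $\hS(V)$, functorially, as the homotopy limit of a tower of $2$-finite spaces.

Let $\eta$ be a bundle of rank at least $2$ over a space $W$ of the homotopy type of a CW complex. Applying these constructions fibrewise \cite[I.8]{BK} gives a tower of fibrations $T_k(\eta)$ over $W$ with $2$-finite fibres, its limit $\hS(\eta)\to W$, and a map $S(\eta)\to\hS(\eta)$ over $W$. A \emph{$2$-adic section} of $\eta$ is a section of $\hS(\eta)$.
\end{definition}

A nowhere zero section gives a $2$-adic section, and $2$-adic sections can be pulled back. If $\eta$ has a $2$-adic section, then its mod $2$ Euler class is zero, because that class vanishes in $H^*(S(\eta))=H^*(\hS(\eta))$.

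We shall quote the following results. As usual $(\cdot)^{hG}$ denotes homotopy fixed points, that is, sections of the associated fibration over $BG$.

\begin{theorem}\label{quoted}
\begin{enumerate}
\item {\rm(The Sullivan conjecture \cite{Mi,Ca,La}.)} If $V$ is a unitary representation of a finite $2$-group $G$ and $\dim V^G\ge2$, then $\hS(V^G)\to\hS(V)^{hG}$ is a weak equivalence.
\item {\rm(\cite{FM,Mc}.)} If $P$ is the classifying space of a compact Lie group, or a simply connected infinite loop space, then the inclusion of constant maps $\hS(V)\to\mathrm{Map}(P,\hS(V))$ is a weak equivalence.
\item {\rm(\cite[Lecture 29, Proposition 1]{Lu}; see also \cite{Sh,Ma}.)} If $J^\bullet$ is a cosimplicial space with $2$-finite terms and empty homotopy limit, then the direct sum total complex of the simplicial cochain complex $C^*(J^\bullet)$ is acyclic.
\end{enumerate}
\end{theorem}

Part (3) is a case of the fact that mod $2$ cochains carry totalizations of $2$-profinite spaces to geometric realizations.

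\begin{lemma}\label{compact}
Let $W$ be the increasing union of subcomplexes $W_k$. If $T_k(\eta)$ has a section over $W_k$ for every $k$, then $\eta$ has a $2$-adic section over $W$. In particular, if $\eta$ has no $2$-adic section over $W$, it has none over some $W_k$.
\end{lemma}

\begin{proof}
The spaces of sections of $T_k(\eta)$ over $W_k$ form a tower of fibrations. Each is nonempty and, by obstruction theory, has finitely many components. Choose a compatible sequence of components, and lift a point successively through them.
\end{proof}

\begin{lemma}\label{twist}
Let $\eta,\xi_2,\xi_3$ be bundles over a complex $X$, where $\eta$ has rank at least $2$ and no $2$-adic section. There are a connected complex $Q$ and stably trivial bundles $\zeta_2,\zeta_3$ over $Q$, of ranks $2$ and $3$, such that
\[
\eta'=\eta\oplus(\xi_2\otimes\zeta_2)\oplus(\xi_3\otimes\zeta_3)
\]
has no $2$-adic section over $X\times Q$.
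\end{lemma}

\begin{proof}
Let $\chi$ be a faithful character of $G=\Z/4$. The representations $\chi\oplus\chi^{-1}$ and $\chi\oplus\chi\oplus\chi^{-2}$ have determinant one and no nonzero fixed vectors. They embed $G$ in $SU(2)\times SU(3)$. For $3\le k\le\infty$ put $Q_k=(SU(k)\times SU(k))/G$, and let $\zeta_2,\zeta_3$ be the associated bundles. For finite $k$ the bundle $\zeta_i\oplus\C^{k-i}$ is trivial, since its defining representation extends to $SU(k)\times SU(k)$.

Over $X\times Q_\infty$ the bundle $\eta'$ is pulled back from $X\times BG$, along a map with homotopy fibre $SU\times SU$. Take sections first along these fibres. By Theorem \ref{quoted}(2), the spaces of $2$-adic sections of $\eta'$ over $X\times Q_\infty$ and over $X\times BG$ are weakly equivalent. The latter is the space of sections of a fibration over $X$ with fibres $\hS(\eta'_x)^{hG}$. By Theorem \ref{quoted}(1), the natural map from $\hS(\eta)$ to this fibration is a fibrewise weak equivalence. So $\eta'$ has no $2$-adic section over $X\times Q_\infty$. By Lemma \ref{compact} we may take $Q=Q_k$ for some finite $k$.
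\end{proof}

We shall use Gysin maps in the following form. Let $M_0$ be a closed submanifold of codimension $c$ in a smooth manifold $M$, and let $p\colon Z\to M$ be continuous, with $Z$ locally compact. Pulling back the Thom morphism $(\Ft)_{M_0}[-c]\to(\Ft)_M$ gives
\[
H_c^j(p^{-1}M_0)\longrightarrow H_c^{j+c}(Z).
\]
No transversality is needed. This map is natural for proper maps of spaces over $M$. Followed by restriction to $p^{-1}M_0$, it is multiplication by the mod $2$ Euler class of the normal bundle. The same construction applies equivariantly, and to a subbundle of a vector bundle in place of $M_0\subset M$.

\begin{definition}\label{gamma}
Let $Y$ be a finite-dimensional locally compact metrizable space carrying a continuous field of finite-dimensional Hilbert spaces. The dimension of the fibres may vary. Let $F$ be a finite-dimensional vector space with a linear map to the continuous sections of the field. Assume that $F$ \emph{spans}, meaning that it maps onto every fibre. Put
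\[
Z(Y,F)=\{(y,f)\in Y\times F: f(y)=0\},\qquad \Gamma^j(Y)=H_c^{j+\dim F}(Z(Y,F)).
\]
If $Y$ is compact, then $Z(Y,F)\to F$ is proper. The \emph{Euler class} $e(Y)\in\Gamma^0(Y)$ is the pullback of the generator of $H_c^{\dim F}(F)$. In defining $\Gamma^*$ we also allow $F$ to be a vector bundle over $Y$ which maps onto the field.
\end{definition}

\begin{lemma}\label{formal}
The groups $\Gamma^*(Y)$ and the class $e(Y)$ do not depend on $F$. The groups have a long exact sequence for a closed subset and its complement, and a K\"unneth formula for the direct sum of two fields over a product. If $Y'\to Y$ is a map of compact spaces and the field is pulled back, then $e(Y)$ pulls back to $e(Y')$. If this map is onto and has contractible fibres, then $\Gamma^*(Y)\cong\Gamma^*(Y')$.
\end{lemma}

\begin{proof}
For the first assertion it suffices to compare $F\subset F'$. The inverse image of $F$ in $Z(Y,F')$ is $Z(Y,F)$, so there is a Gysin map, which preserves the Euler class by naturality. Since $F$ spans, the fibre of $Z(Y,F')$ over any $y\in Y$ maps linearly onto $F'/F$, with kernel the fibre of $Z(Y,F)$. Hence the Gysin map is an isomorphism over each point of $Y$, and therefore over $Y$ by proper base change. The other assertions are standard properties of $H_c^*$, the last being the Vietoris--Begle theorem.
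\end{proof}

\begin{definition}\label{obstructed}
A triple $(X,E,\eta)$ is \emph{obstructed} if $X$ is a connected complex, $E$ is a bundle over $X$ with a nowhere zero section, and $\eta$ is a bundle over $X$ of rank at least $2$ with no $2$-adic section. Put $D=\End(E)$ and regard $\eta$ as a projection in some $M_r(D)$. Note that $1_D\not\precsim\eta$.

Let $B$ be a finitely generated unital \CA\ with a unital homomorphism $D\to B$. Let $S^N(B)$ be the compact space of states $\phi$ whose GNS triple $(\pi_\phi,H_\phi,v_\phi)$ has $\dim H_\phi\le N$. It carries the field with fibres $\pi_\phi(\eta)H_\phi^r$ and sections
\[
\phi\longmapsto\pi_\phi(f)v_\phi\qquad(f\in\eta B^r).
\]
The words of length less than $N$ in self-adjoint generators of $B$, applied to $v_\phi$, span $H_\phi$. Hence some finite-dimensional $F\subset\eta B^r$ spans this field. Also $\phi$ is determined by its values on words of length at most $2N$, so $S^N(B)$ is finite-dimensional. We call $B$ \emph{obstructed} if $e(S^N(B))\ne0$ for some $N$.
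\end{definition}

The next proof combines the resolution of a discriminant by simplices, as in Vassiliev \cite{Va}, with Anderson's cosimplicial model of a mapping space \cite{An}.

\begin{lemma}\label{bridge}
If $(X,E,\eta)$ is obstructed, then $D=\End(E)$ is obstructed.
\end{lemma}

\begin{proof}
By Lemma \ref{compact}, some $T=T_k(\eta)$ has no section over $X$. Order the vertices of a triangulation of $X$, and let $K$ be the resulting simplicial set. Each $\sigma$ in the finite set $K_p$ is a map $\Delta^p\to X$. The spaces
\[
J^p=\{(t,(x_\sigma)_{\sigma\in K_p}): t\in\Delta^p,\ x_\sigma\in T_{\sigma(t)}\}
\]
are $2$-finite and form a cosimplicial space over $\Delta^\bullet$. The map $J^\bullet\to\Delta^\bullet$ is a Reedy fibration, because its matching maps forget the coordinates indexed by nondegenerate simplices. Since $\Delta^\bullet$ is Reedy cofibrant and termwise contractible, the homotopy limit of $J^\bullet$ is equivalent to the space of cosimplicial sections of $J^\bullet\to\Delta^\bullet$. These are the sections of $T$ over $|K|=X$, so there are none. By Theorem \ref{quoted}(3), the cocycle $1\in C^0(J^0)$ is the total coboundary of an element of $\bigoplus_{p\le s}C^{p-1}(J^p)$ for some $s$. Consequently there are no chains $c_p\in C_p(J^p)$, $0\le p\le s$, such that
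\begin{equation}\label{chains}
\langle1,c_0\rangle=1,\qquad \partial c_p=\sum_{i=0}^p d^i_*c_{p-1}\quad(1\le p\le s),
\end{equation}
where the $d^i$ are the coface maps. We assume that $D$ is not obstructed and construct such chains.

Let $\mathbb D$ be the CW complex with one $p$-simplex for each $p\le s$, all faces of which are identified with the $(p-1)$-simplex. The face maps of $K$ are onto. Hence the finite set $X_t=\{\sigma(t):\sigma\in K_p\}$ depends only on the image of $t\in\Delta^p$ in $\mathbb D$. Let $Y$ be the compact space of pairs $(t,\mu)$, where $t\in\mathbb D$ and $\mu$ is a probability measure on $X_t$. Fix a unit section $v$ of $E$. The states $a\mapsto\int\langle av,v\rangle\,d\mu$ define a map $Y\to S^N(D)$ for some $N$. Thus $e(Y)=0$.

Let $F$ span over $S^N(D)$, and put $L=\dim F$. Each $f\in F$ gives a section $fv$ of $\eta$. Put
\[
\Lambda=\{(t,f)\in\mathbb D\times F: fv\text{ has no zero on }X_t\}.
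\]
The space $Z(Y,F)$ maps properly onto the complement of $\Lambda$, and the fibres are simplices. So the pullback of the generator of $H_c^L(F)$ to $\mathbb D\times F$ vanishes on this complement. It therefore comes from a class in $H_c^L(\Lambda)$. Represent that class by a singular cocycle $\alpha$ supported in a compact set $\Lambda_0\subset\Lambda$.

Let $z$ be a fundamental chain of a ball in $F$ whose interior contains the projection of $\Lambda_0$. Subdivide all the chains $\Delta^p\times z$, $p\le s$, barycentrically the same number of times, until the image of every simplex either misses $\Lambda_0$ or lies in $\Lambda$. Cap them with the pullback of $\alpha$. We obtain $p$-chains in the inverse images $\Lambda^p\subset\Delta^p\times F$ of $\Lambda$. They satisfy \eqref{chains}, since $\Delta^p\times\partial z$ misses $\Lambda_0$. Evaluating $fv/\|fv\|$ at the points $\sigma(t)$ gives maps $\Lambda^p\to J^p$ which commute with cofaces. The images of our chains contradict the first paragraph.
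\end{proof}

\begin{lemma}\label{borel}
Let $U$ be a compact Lie group, $R$ a finite $U$-CW complex, $\xi$ an equivariant bundle over $R$, and $F$ a finite-dimensional space of invariant sections of $\xi$. Suppose that the following hold for every $x\in R$, with stabilizer $L$:
\begin{enumerate}
\item $\{f(x):f\in F\}=\xi_x^L$, and this space has dimension at least $2$;
\item there is a central $z\in L$ with $z^2=1$ and $\xi_x^z=\xi_x^L$.
\end{enumerate}
If $\xi$ has a $2$-adic section over $R\times_UEU$, then the field spanned by $F$ over $Y=R/U$ has $e(Y)=0$.
\end{lemma}

\begin{proof}
For open $O\subset Y$, let $\mathcal N(O)$ be the open set of those $f\in F$ with no zero over $\overline O$. Let $\mathcal S(O)$ be the space of $2$-adic sections of $\xi$ over the inverse image of $O$ in $R\times_UEU$. Normalizing sections gives a map of presheaves $\mathcal N\to\mathcal S$. We claim that $C_*(\mathcal N)\to C_*(\mathcal S)$ is a quasi-isomorphism on the stalk at every orbit $Ux$.

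The first stalk is the chain complex of $\{f:f(x)\ne0\}\simeq S(\xi_x^L)$. The orbit has arbitrarily small invariant neighbourhoods which deformation retract onto it equivariantly. So the second stalk has the homology of $\hS(\xi_x)^{hL}$. By (2) and Theorem \ref{quoted}(1), the map $\hS(\xi_x^L)\to\hS(\xi_x)$ is an equivalence on homotopy fixed points of the normal subgroup $\langle z\rangle$, and hence on those of $L$. By Theorem \ref{quoted}(2),
\[
\hS(\xi_x)^{hL}\simeq\mathrm{Map}(BL,\hS(\xi_x^L))\simeq\hS(\xi_x^L).
\]
Under these equivalences our map is the completion map of $S(\xi_x^L)$. This proves the claim.

A point of $\mathcal S(Y)$ splits the augmentation $C_*(\mathcal S)\to\Ft$. Hence the augmentation of the sheafified complex $C_*(\mathcal N)$ has a right inverse in the derived category of sheaves on $Y$.

Let $p$ and $p'$ be the projections to $Y$ of $Z(Y,F)$ and of its complement in $Y\times F$. There is a distinguished triangle
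\[
Rp'_!\Ft[\dim F]\longrightarrow\Ft\xrightarrow{\ e(Y)\ }Rp_!\Ft[\dim F].
\]
Poincar\'e duality for open subsets of $F$ identifies $C_*(\mathcal N(O))$ with $R\Gamma_c(\mathcal N(O);\Ft)[\dim F]$, naturally in $O$. Extension by zero maps the latter presheaf to $Rp'_!\Ft[\dim F]$, and this is a quasi-isomorphism on stalks. The first arrow of the triangle is thereby identified with the augmentation. It has a right inverse, so $e(Y)=0$.
\end{proof}

\section{Adjoining projections to homogeneous $C^*$-algebras}

We now show that a self-adjoint element can be given an approximate spectral gap without losing the obstruction (Theorem \ref{cut}). Convexity enters through the next lemma. Its point is that one step of convex combination suffices, so that dimensions of representations stay bounded.

\begin{lemma}\label{square}
Let $M$ be a connected smooth manifold of dimension $L$ without boundary, $p\colon Z'\to M$ a proper map of locally compact metrizable spaces, and $Z\subset Z'$ a closed subset. Suppose that $\mu\colon Z\times_MZ\times[0,1]\to Z'$ is a continuous map over $M$ with
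\[
\mu(x,y,t)=\mu(y,x,1-t),\qquad \mu(x,y,0)=\mu(x,x,t)=x.
\]
Let $\omega\in H_c^L(Z)$ be the pullback of the generator $[M]$ of $H_c^L(M)$. Then the image of $H_c^j(Z')\to H_c^j(Z)$ is zero for $j>L$, and is $\{0,\omega\}$ for $j=L$.
\end{lemma}

\begin{proof}
Let $j\ge L$, and let $\alpha'\in H_c^j(Z')$ have nonzero restriction $\alpha$. Let $G=\Z/2$ act by $(x,y,t)\mapsto(y,x,1-t)$, and write $H^*(BG)=\Ft[u]$. As $\mu$ is proper and invariant, $\mu^*\alpha'$ is a class in Borel equivariant cohomology with compact supports. The Gysin map for the diagonal of $M\times M$ sends it to a class
\[
\beta\in H^{j+L}_{c,G}(Z\times Z\times[0,1])=H^{j+L}_{c,G}(Z\times Z).
\]
The restriction of $\beta$ to the diagonal $Z$ is
\begin{equation}\label{diag}
\alpha\,(u^L+w_1u^{L-1}+\dots+w_L),
\end{equation}
where the $w_i$ are the pullbacks of the Stiefel--Whitney classes of $M$.

We use Steenrod's description of the cohomology of the quadratic construction \cite[Chapters VII, VIII]{SE}. It applies to the one-point compactification of $Z$ by continuity of \v Cech cohomology. It allows us to write
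\[
\beta=\mathrm{tr}(\gamma)+\sum_{2k\le j+L}u^{j+L-2k}P(\gamma_k),\qquad \gamma_k\in H_c^k(Z).
\]
Here the transfer $\mathrm{tr}(\gamma)$ restricts to zero on the diagonal. The external square $P(\gamma_k)$ restricts to $\sum_iu^{k-i}\mathrm{Sq}^i\gamma_k$. Compare with \eqref{diag} the terms of lowest degree in $H_c^*(Z)$. We find that $\gamma_k=0$ for $k<j$ and that $\gamma_j=\alpha$. In particular $2j\le j+L$. Hence $j=L$ and $\beta=\mathrm{tr}(\gamma)+P(\alpha)$.

Now forget the group action. Let $z$ be a linear functional on $H_c^L(Z)$, extended by zero in the other degrees. Since $z\otimes z$ vanishes on transfers, $(z\otimes z)(\beta)=z(\alpha)^2$.

We can also compute $\beta$ at $t=0$. There it is the pullback, under $1\times p$, of the Gysin image of $\alpha$ for the graph $Z\subset Z\times M$. Integration of this Gysin image over $M$ returns $\alpha$, so its K\"unneth component of bidegree $(L,L)$ is $\alpha\otimes[M]$. Thus $z(\alpha)^2=z(\alpha)z(\omega)$ for every $z$. Since $\alpha\ne0$, this forces $\alpha=\omega$.
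\end{proof}

\begin{definition}\label{equiv}
Suppose that a product $U$ of unitary groups acts compatibly on $Y$, on its field, and on $F$. Put
\[
\Gamma_U^j(Y)=\Gamma^{j+\dim V}((Y\times V)/U),
\]
where $V$ is a sufficiently highly connected closed free $U$-manifold, for instance a Stiefel manifold.

The right side vanishes for $j>\dim Y$. By Poincar\'e duality, a second such manifold $V'$ has no cohomology in a long range just below its top degree. So integration along the fibres of $(Y\times V\times V')/U\to(Y\times V)/U$ is an isomorphism in any prescribed degree. This shows that $\Gamma_U^j$ does not depend on $V$. The same argument gives $\Gamma_U^*(Y)=\Gamma^*(Y/U)$ for a free action. The exact sequences and the K\"unneth formula carry over. For a subgroup $L\subset U$ of the same kind, the definition gives $\Gamma_U^*(U\times_LY)=\Gamma_L^*(Y)$.

Let $Y^1\subset Y^2\subset\cdots$ be such spaces, each closed in the next. Call this sequence \emph{negligible in degrees $\ge j_0$} if for every $N$ there is $N'\ge N$ such that $\Gamma_U^j(Y^{N'})\to\Gamma_U^j(Y^N)$ is zero for all $j\ge j_0$. In an exact sequence of inverse systems of groups, this kind of vanishing passes from the two outer terms to the middle one.
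\end{definition}

Fix an obstructed triple $(X,E,\eta)$, a self-adjoint $h\in D=\End(E)$, and $\ep>0$. Put $a_\pm=(\pm h-\ep)_+$. Let $\tB$ be the universal \CA\ generated by a unital copy of $D$ and a positive contraction $g$ with
\[
ga_+=a_+,\qquad ga_-=0.
\]
Let $B$ be its quotient by the relation $g^2=g$, and let $q$ be the image of $g$ in $B$. The element
\begin{equation}\label{gap}
a_+-a_-+\ep(2q-1)
\end{equation}
of $B$ is self-adjoint and invertible, and is within $2\ep$ of $h$.

\begin{lemma}\label{key}
The algebra $B$ is obstructed.
\end{lemma}

\begin{proof}
Sending $g$ to a suitable continuous function of $h$ gives a retraction $\tB\to D$. It embeds $S^N(D)$ in $S^N(\tB)$, with the same field. So $\tB$ is obstructed, by Lemma \ref{bridge}. Suppose that $B$ is not obstructed. The function $\phi\mapsto\rank\pi_\phi(g-g^2)$ is lower semicontinuous on $S^N(\tB)$. Let $\Sigma_m^N$ be the locally closed set on which it equals $m$. We shall prove:
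\begin{equation}\label{claim}
\text{for each $m\ge0$, the sequence $(\Sigma_m^N)_N$ is negligible in degrees $\ge0$.}
\end{equation}
By the exact sequences, the same then holds for the compact sets $\Sigma_0^N\cup\dots\cup\Sigma_m^N$. Their Euler classes are compatible with restriction, so they all vanish. Taking $m=N$ gives $e(S^N(\tB))=0$ for every $N$, which is a contradiction.

\smallskip\noindent\emph{Step 1: states with marked vectors.}
Let $\Omega_m$ be the set of Hermitian $m\times m$ matrices with spectrum in $(0,1)$. Let $\cW_m^N$ be the set of isomorphism classes of quadruples $(\pi,H,v,w)$ of the following kind. The map $\pi$ is a unital representation of $B$ on $H$, with $\dim H\le N$. The vector $v\in H$ has norm one. The linear map $w=(w_1,\dots,w_m)\colon\C^m\to H$ satisfies
\[
\pi(q)w=0,\qquad\pi(a_-)w=0,\qquad w^*w\in\Omega_m.
\]
Finally, $v,w_1,\dots,w_m$ generate $H$ as a $B$-module. Such a quadruple is the GNS representation of a positive functional on $M_{m+1}(B)$, and we use the weak$^*$ topology. The map $w^*w\colon\cW_m^N\to\Omega_m$ is proper. The group $U(m)$ acts by composition with $w$.

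Give $\cW_m^N$ the field $\pi(\eta)H^r$. If $F_0\subset\eta B^r$ is a sufficiently large finite-dimensional complex subspace, then $F=F_0^{m+1}$ spans this field, through the sections
\[
\pi(f_0)v+\sum_{i=1}^m\pi(f_i)w_i .
\]
This is equivariant for the natural action of $U(m)$ on the last $m$ coordinates. For $m\ge1$ define $\cW_m'^N$ in the same way, omitting $v$ and $f_0$.

We claim that $(\cW_m^N)_N$ and $(\cW_m'^N)_N$ are $U(m)$-equivariantly negligible in degrees $\ge0$. Choose $F_0$ large enough for dimension $2N$. Apply Lemma \ref{square} to
\[
M=(\Omega_m\times F\times V)/U(m),\qquad Z=(Z(\cW_m^N,F)\times V)/U(m),
\]
with $Z'$ defined like $Z$ but with $2N$ in place of $N$. The map $\mu$ is convex combination of positive functionals. It preserves the value of $w^*w$, the conditions on $w$, and the vanishing of a given section. Since $\dim\Omega_m=m^2=\dim U(m)$, we have
\[
\dim M=\dim F+\dim V .
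\]
So the lemma gives the claim in positive degrees. In degree zero it remains to show that $\omega=0$.

The class $[M]$ is the Gysin image of the top class of the closed submanifold $\{\frac12 1_m\}\times F_0\times\{\mathrm{pt}\}$, where $F_0$ is the first summand of $F$. The inverse image of this submanifold in $Z$ maps properly to $Z(S^N(B),F_0)$, by taking the vector state of $v$. Therefore $\omega$ is the Gysin image of a pullback of $e(S^N(B))$, which we assumed to be zero. For $\cW_m'^N$ use the unit vector $\sqrt2\,w_1$ in place of $v$. This proves the claim. The case $m=0$ is \eqref{claim} for $\Sigma_0^N=S^N(B)$.

\smallskip\noindent\emph{Step 2: a stratification of $\cW_m^N$.}
A point of $\cW_m^N$ gives a representation of $\tB$ on $H$ in which
\[
g=\pi(q)+ww^*.
\]
The range of $g-g^2$ is $w\C^m$, and $\pi(q)$ is the spectral projection of $g$ at $1$. The resulting map $\cW_m^N\to S^N(\tB)$, given by the vector state of $v$, is continuous. Indeed, the value of that state on a word is a polynomial in values of the original functional.

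Put $H_1=\tB v$ and $H_2=H\ominus H_1$. Both subspaces reduce $g$, hence also $\pi(q)$ and $ww^*$. It follows that $\C^m$ is the orthogonal direct sum of $w^*H_1=w^{-1}H_1$ and $w^*H_2=w^{-1}H_2$. The integer $k=\dim w^*H_1$ is the rank of $g-g^2$ on $H_1$, so it is lower semicontinuous.

Let $\cW_m^{\circ N}$ be the open set on which $k=m$, or equivalently $H_1=H$. On this set $v$ is cyclic for $\tB$, so $U(m)$ acts freely. Since $g$ determines $w$ up to this action, we get a continuous bijection
\begin{equation}\label{quot}
\cW_m^{\circ N}/U(m)\longrightarrow\Sigma_m^N .
\end{equation}
It is proper. To see this, let $\phi_i\to\phi$ in $\Sigma_m^N$. Along a subsequence the GNS representations, realized on one Hilbert space, converge to a representation containing $\pi_\phi$. So the $m$ eigenvalues of $\pi_{\phi_i}(g)$ in $(0,1)$ converge to those of $\pi_\phi(g)$, and the corresponding matrices $w^*w$ stay in a compact subset of $\Omega_m$. Thus \eqref{quot} is a homeomorphism. It identifies the fields, and so
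\begin{equation}\label{free}
\Gamma^*_{U(m)}(\cW_m^{\circ N})=\Gamma^*(\Sigma_m^N).
\end{equation}

On the stratum with a fixed value $k<m$, the subspace $w^*H_1$ varies continuously, because it has constant dimension and is spanned by the continuous vectors $w^*bv$, $b\in\tB$. Decomposition into $H_1$ and $H_2$, with direct sum as its inverse, identifies this stratum with the part of
\[
U(m)\times_{U(k)\times U(m-k)}\bigl(\cW_k^{\circ N}\times\cW_{m-k}'^N\bigr)
\]
on which $\dim H_1+\dim H_2\le N$. The field is the direct sum of the two fields. The whole displayed space lies between the strata for $N$ and for $2N$, so we may use it to test negligibility. By \eqref{free} and Definition \ref{equiv}, its equivariant group in degree $j$ is
\begin{equation}\label{kunneth}
\bigoplus_{a+b=j}\Gamma^a(\Sigma_k^N)\otimes\Gamma^b_{U(m-k)}(\cW_{m-k}'^N).
\end{equation}

\smallskip\noindent\emph{Step 3: induction on $m$.}
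Assume \eqref{claim} for all $k<m$. If $a+b\ge-1$, then $a\ge0$ or $b\ge0$. By \eqref{kunneth} and Step 1, every stratum with $k<m$ is therefore negligible in degrees $\ge-1$. So is their union $\cW_m^N\setminus\cW_m^{\circ N}$. Step 1 and the exact sequence
\[
\Gamma^{j-1}_{U(m)}(\cW_m^N\setminus\cW_m^{\circ N})\longrightarrow\Gamma^j(\Sigma_m^N)\longrightarrow\Gamma^j_{U(m)}(\cW_m^N)
\]
now give \eqref{claim} for $m$.
\end{proof}

The representations which carry this obstruction have varying dimensions. The next step is to pad them to a common dimension.

Place $X$ in a Euclidean space, and realize $E$ as the range of a semialgebraic projection $p\in M_s(C(X))$. Such a $p$ is obtained by polynomial approximation and functional calculus. Then $D$ is generated by the compressions by $p$ of the matrix units and of their products with the coordinate functions. Assume from now on that $h$ is a polynomial in these generators. Then the space $\Rep_n$ of unital representations of $B$ on $\C^n$ is a compact semialgebraic $U(n)$-set. Put
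\[
R_n=\Rep_n\times S(\C^n),\qquad Y_n=R_n/U(n),\qquad\cM_n=\Rep_n/U(n).
\]
By \cite{PS}, $R_n$ is a finite $U(n)$-CW complex, and the orbit spaces are complexes. Taking vector states gives $\rho\colon Y_n\to S^n(B)$. We give $Y_n$ the pulled back field.

\begin{lemma}\label{pad}
There is $n$ such that $e(Y_n)\ne0$.
\end{lemma}

\begin{proof}
By Lemma \ref{key}, choose $N$ with $e(S^N(B))\ne0$. Direct sum makes $\cM=\coprod_{n\ge0}\cM_n$ a commutative topological monoid, which acts on $\coprod Y_n$. Write $y\le y'$ if $y'=y+x$ for some $x\in\cM$. In that case $x$ is unique and, by compactness, depends continuously on $(y,y')$. Also $\rho(y)=\rho(y')$.

Let $P$ be the compact subspace of the join $Y_1*\dots*Y_N$ consisting of the convex combinations of chains $y_0<\dots<y_p$. Then $\rho$ induces a surjection $P\to S^N(B)$. The fibre over $\phi$ is a cone, whose apex is the GNS representation of $\phi$. Hence $e(P)\ne0$ by Lemma \ref{formal}. It now suffices to find, for some $n\ge N$, a continuous map $\Pi\colon P\to Y_n$ commuting with $\rho$.

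We use group completion. Let $c\in\cM$ be the sum of one point from each component of $\cM_1,\dots,\cM_N$. Let $\cM[-c]$ be the direct limit of $\cM$ under repeated addition of $c$. Its elements are formal differences $x-jc$, and each compact subset lies in a finite stage. If $x\in\cM_k$ with $k\le N$, there is $x'$ such that $x+x'$ is joined to $c$ by a path. So translation by $x$ is a weak equivalence of $\cM[-c]$. We also allow formal differences $y-jc$ as values of $\Pi$. They are removed at the end by adding a large multiple of $c$, which does not change $\rho$. A bar will mean that the vector is forgotten.

For $I=\{k_0<\dots<k_p\}\subset\{1,\dots,N\}$, the chains with these dimensions form the complex
\[
P_I=Y_{k_0}\times\cM_{k_1-k_0}\times\dots\times\cM_{k_p-k_{p-1}}.
\]
The space $P$ is obtained by attaching the spaces $P_I\times\Delta^p$ along $P_I\times\partial\Delta^p$, in order of increasing $p$. In this order we construct $\Pi$, together with a homotopy from $\overline\Pi$ to the constant map $0$ in $\cM[-c]$. We require that on $P_I\times\Delta^p$
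\[
\Pi=y_0+r\quad\text{for a continuous map }r\colon P_I\times\Delta^p\to\cM[-c].
\]
On $P_I\times\partial\Delta^p$ the map already constructed has this form. On the face opposite to $y_0$ this is because $y_0\le y_1$. Addition of $\overline y_0$ is a fibrewise weak equivalence of $P_I\times\cM[-c]$ over $P_I$, and hence a weak equivalence of $\mathrm{Map}(P_I,\cM[-c])$. The homotopy extension and lifting property for $(\Delta^p,\partial\Delta^p)$ therefore extends both $r$ and the homotopy from $\overline y_0+r$ to $0$. This completes the induction.
\end{proof}

\begin{definition}\label{corr}
Let $X$ and $X'$ be connected complexes. A \emph{correspondence} from $X$ to $X'$ is a bundle $\cH$ over $X'$ with a unital homomorphism $C(X)\to\End(\cH)$. It sends a bundle $\xi$ over $X$ to a bundle $\cH(\xi)$ over $X'$. It also gives unital homomorphisms $\End(\xi)\to\End(\cH(\xi))$, written $a\mapsto\cH(a)$, and a map $\cH_*\colon K^*(X)\to K^*(X')$ which preserves the reduced groups $\tK^*$.

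Correspondences can be added, composed, pulled back, and tensored with bundles over $X'$. For $x\in X$, let $\ev_x$ be the trivial line bundle on which $C(X)$ acts by evaluation at $x$. The induced map $\ev_*$ is given by the rank and does not depend on $x$. By Morita equivalence, every unital homomorphism $\End(E)\to\End(E')$ comes from a correspondence with $\cH(E)=E'$.
\end{definition}

\begin{theorem}\label{cut}
Let $(X,E,\eta)$ be obstructed, let $\cG\subset\End(E)$ be a finite set of self-adjoint elements, and let $\delta>0$. There is a correspondence $\cH$ from $X$ to a connected complex $X'$ such that $(X',\cH(E),\cH(\eta))$ is obstructed and each $\cH(h)$, $h\in\cG$, is within $\delta$ of an invertible self-adjoint element.
\end{theorem}

\begin{proof}
By composing correspondences we reduce to $\cG=\{h\}$. After a small perturbation, $h$ is a polynomial in the generators. Take $\ep<\delta/4$, and let $n$ be given by Lemma \ref{pad}.

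Over $R_n$ consider the equivariant bundle $\xi_{(\pi,v)}=\pi(\eta)(\C^n)^r$. Its invariant sections include $\pi(f)v$ for $f\in F$, where $F$ spans over $S^n(B)$. Let $H_v=\pi(B)v$. The stabilizer $L$ of $(\pi,v)$ acts trivially on $H_v$. It contains the central element $z$ which is $1$ on $H_v$ and $-1$ on $H_v^\perp$. Hence
\[
\xi_{(\pi,v)}^L=\xi_{(\pi,v)}^z=\pi(\eta)H_v^r=\{\pi(f)v:f\in F\},
\]
and this space has dimension at least $2$. By Lemmas \ref{borel} and \ref{pad}, $\xi$ has no $2$-adic section over $R_n\times_{U(n)}EU(n)$. Write $EU(n)$ as the union of the Stiefel manifolds $V_n(\C^k)$. By Lemma \ref{compact}, $\xi$ has no $2$-adic section over some component $X'$ of some $R_n\times_{U(n)}V_n(\C^k)$. This component is compact and semialgebraic, hence a complex.

Let $E'$ be the bundle over $X'$ associated with the representation $\C^n$ of $U(n)$. It has the unit section $v$. The representations $\pi$ define a unital homomorphism $B\to\End(E')$ which sends $\eta$ to $\xi$. Its restriction to $D$ gives $\cH$, and the image of \eqref{gap} is the required invertible element.
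\end{proof}

\section{A nonclassification theorem for simple AH-algebras\\ with real rank zero}

Theorem \ref{cut} gives no control over $K$-theory. The following lemma provides the correction terms, which Lemma \ref{twist} will make harmless.

\begin{lemma}\label{correct}
Let $\cH$ and $\cR$ be correspondences from $X$ to $W$. Let $E$ be a bundle over $X$, let $\cG\subset\End(E)$ be a finite set of self-adjoint elements, and let $\Phi\subset X$ be finite. There are correspondences $\cK_2,\cK_3$ from $X$ to $W$ and an integer $j\ge0$ such that:
\begin{enumerate}
\item $\cH_*+2(\cK_2)_*+3(\cK_3)_*$ agrees with $\cR_*$ on $\tK^*(X)$ and sends $1$ to $j\cdot1$;
\item $\cK_2$ and $\cK_3$ contain $\ev_x$ as a direct summand for every $x\in\Phi$;
\item $\cK_2(h)$ and $\cK_3(h)$ are limits of invertible self-adjoint elements for every $h\in\cG$.
\end{enumerate}
\end{lemma}

\begin{proof}
The spaces of unital homomorphisms $C(X)\to M_k$, stabilized by evaluation at a base point, form a connected $H$-space under direct sum \cite{Se,DN}. So the evaluation map from $X$ into this space has an additive inverse up to homotopy. That is, there is a correspondence $\mathcal I$ from $X$ to $X$ such that $\mathrm{id}\oplus\mathcal I$ is homotopic to a sum of point evaluations.

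For any correspondence $\cK$ from $X$ to $W$, the sum $\cK\oplus(\cK\circ\mathcal I)$ then acts on $K$-theory as $\ev_x\otimes\xi$ for some bundle $\xi$. Adding $\ev_x\otimes\xi'$, with $\xi\oplus\xi'$ trivial, gives a multiple of $\ev_*$. Thus the maps $\cK_*$ form a group modulo $\Z\,\ev_*$.

The map $\lambda=\cR_*-(\ev_x\otimes\cR(1))_*$ agrees with $\cR_*$ on $\tK^*(X)$ and kills $1$. Choose $\cK_2$ and $\cK_3$ with
\[
(\cK_2)_*\equiv\cH_*-\lambda,\qquad(\cK_3)_*\equiv\lambda-\cH_*\pmod{\Z\,\ev_*}.
\]
Then (1) holds. It continues to hold, with a larger $j$, when point evaluations are added.

Enlarge $\Phi$ so that each noninvertible $h\in\cG$ is singular at some point of $\Phi$. Choose $t\ge1$ such that both bundles $\cK_i(E)$ embed in the trivial bundle of rank $t$. Add to each $\cK_i$ the sum of $t$ copies of $\ev_x$ for every $x\in\Phi$. This gives (2). The image of a noninvertible $h\in\cG$ now has the form $h'\oplus0\oplus h''$, where the first two summands act on isomorphic bundles and $h''$ has finite spectrum. Since $\left(\begin{smallmatrix}h'&\delta\\\delta&0\end{smallmatrix}\right)$ is invertible for every $\delta>0$, we get (3).
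\end{proof}

\begin{theorem}\label{main}
Let $C$ be an infinite-dimensional unital separable simple \CA\ in $\LBD$ which has $\TR(C)=0$ and satisfies the {\rm UCT}. There is a unital simple {\rm AH}-algebra $A$ of real rank zero such that:
\begin{enumerate}
\item $(K_0(A),K_0(A)_+,[1_A],K_1(A))\cong(K_0(C),K_0(C)_+,[1_C],K_1(C))$;
\item some projection $\eta\in M_\infty(A)$ satisfies $[\eta]>[1_A]$ and $1_A\not\precsim\eta$.
\end{enumerate}
In particular, $A$ does not have cancellation of projections, $\TR(A)\ne0$, and $A$ is not stably isomorphic to $C$.
\end{theorem}

\begin{proof}
We shall use two standard facts. Over a connected complex of dimension at most $2k$, every $K^0$-class of rank at least $k$ is the class of a bundle. Over a complex of dimension at most $3$, every bundle of rank at least $2$ has a nowhere zero section.

\smallskip\noindent\emph{Step 1: the $K$-theory of $C$.}
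By \cite{EG} and \cite[Theorems 1.5 and 3.9]{L1}, $C$ is the limit of a unital system $(C_m,\gamma_{m,m'})$ in which $C_m$ is a direct sum of endomorphism algebras of bundles over connected complexes $Y_{m,1},\dots,Y_{m,l_m}$ of dimension at most $3$. Discard the summands whose units vanish in the limit. Let $Y_m$ now denote the wedge of these complexes. Then
\[
K_*(C_m)=\Z^{l_m}\oplus\tK^*(Y_m),
\]
where the basis vector $e_i\in\Z^{l_m}$ is the class of the trivial line bundle over $Y_{m,i}$. For $m'>m$ we have
\[
(\gamma_{m,m'})_*(a,b)=(\alpha a,\ \delta a+\beta b).
\]
Here $\alpha=(\alpha_{ki})$ is a matrix of nonnegative integers and $\delta$ takes values in $\tK^0(Y_{m'})$.

The map $\beta$ is induced by a correspondence $\mathcal B$ from $Y_m$ to $Y_{m'}$. To obtain $\mathcal B$, restrict to $Y_{m,i}$, apply the partial map to $Y_{m',k}$, pull back along the retraction $Y_{m'}\to Y_{m',k}$, and sum over $i$ and $k$.

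Every nonzero projection over $C$ dominates arbitrarily many orthogonal nonzero projections, and these are all full. Hence, for fixed $m$, the least entry of $\alpha$ tends to infinity with $m'$. It also follows that the nonzero positive elements of $K_0(C)$ are exactly those represented at some stage by a pair $(a,b)$ with all $a_i>0$.

\smallskip\noindent\emph{Step 2: the inductive data.}
At stage $n$ we shall have an index $m=m(n)$, an obstructed triple $(X,E,\eta)$, and a correspondence $\cR$ from $X$ to $Y_m$. Write $[1_{C_m}]=(u,b_0)$, and put
\[
A_n=\End(E)\oplus M_{u_2}\oplus\dots\oplus M_{u_{l_m}},\qquad K_*(A_n)=\Z^{l_m}\oplus\tK^*(X).
\]
We require that the map
\[
\Theta_n\colon K_*(A_n)\to K_*(C_m),\qquad\Theta_n(a,b)=(a,\cR_*b),
\]
preserve the class of the unit. We shall also have a projection $\eta_n$ over $A_n$ whose first component is $\eta$.

To begin, choose $m$ with $u_1\ge2$, and an integer $k>\max_iu_i$. Let $X=\C P^k\times Y_m$, and let $\cR$ be restriction to a slice $Y_m$. Let $E$ be the pullback of a bundle over $Y_m$ with rank $u_1$ and reduced class $b_0$. Let $\eta$ be the sum of $k$ copies of the Hopf line bundle. Its mod $2$ Euler class is nonzero, so the triple is obstructed. Let $\eta_1$ have rank $k$ in each of the other summands.

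Whenever an algebra $A_n$ has been constructed, fix a dense sequence in its self-adjoint part. Let $\cG_n\subset A_n$ consist of the images of the first $n$ terms of the sequences for $A_1,\dots,A_n$.

\smallskip\noindent\emph{Step 3: the inductive step.}
Let $\cG\subset\End(E)$ be the set of first components of elements of $\cG_n$. Choose a finite nonempty set $\Phi\subset X$ on which every element of $\cG$ attains its norm. Theorem \ref{cut}, with tolerance $1/n$, gives a correspondence $\cH$ from $X$ to a connected complex $X''$. Pull $\cH$ and $\cR$ back to $X''\times Y_m$, and let $\cK_2,\cK_3,j$ be given by Lemma \ref{correct}.

Next choose $m'=m(n+1)>m$ so that every entry of $\alpha$ is at least $j+12+|\Phi|$. Every integer $\ge12$ has the form $2s+3t$ with $s,t\ge2$. So for $1\le i\le l_m$ there are bundles $\xi_{i,2}$ and $\xi_{i,3}$ over $Y_{m'}$, with reduced classes $-\delta e_i$ and $\delta e_i$, such that
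\[
2\rank\xi_{i,2}+3\rank\xi_{i,3}=\begin{cases}\alpha_{11}-j,&i=1,\\ \alpha_{1i},&i\ge2.\end{cases}
\]
Let $Q$ be a connected complex with stably trivial bundles $\zeta_2,\zeta_3$ of ranks $2,3$, to be specified below. Put
\[
X'=X''\times Y_m\times Y_{m'}\times Q.
\]
Fix $x\in X$. Define a correspondence $\cL_1$ from $X$ to $X'$, and bundles $\cL_i$ over $X'$ for $i\ge2$, by
\[
\cL_1=\cH\oplus\bigoplus_{d=2,3}\bigl(\cK_d\oplus(\ev_x\otimes\xi_{1,d})\bigr)\otimes\zeta_d,
\qquad
\cL_i=\bigoplus_{d=2,3}\xi_{i,d}\otimes\zeta_d .
\]
Put $E'=\cL_1(E)\oplus\bigoplus_{i\ge2}\C^{u_i}\otimes\cL_i$. This determines $A_{n+1}$. Define a unital homomorphism $\varphi_n\colon A_n\to A_{n+1}$ as follows. Its first component is
\[
(f_1,\dots,f_{l_m})\longmapsto\cL_1(f_1)\oplus\bigoplus_{i\ge2}f_i\otimes1_{\cL_i}.
\]
For $k\ge2$, its $k$th component consists of $\alpha_{k1}$ point evaluations of $f_1$, including one at every point of $\Phi$, and $\alpha_{ki}$ copies of $f_i$ for each $i\ge2$.

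Put $\eta_{n+1}=\varphi_n(\eta_n)$. Its first component has the form
\[
\eta'=\cH(\eta)\oplus(\xi_2\otimes\zeta_2)\oplus(\xi_3\otimes\zeta_3),
\]
where $\xi_2$ and $\xi_3$ are bundles over $X''\times Y_m\times Y_{m'}$ which do not depend on $Q$. The bundle $\cH(\eta)$ has no $2$-adic section over this product, since it has none over $X''$. Now choose $Q,\zeta_2,\zeta_3$ by Lemma \ref{twist}. As $E'$ contains $\cH(E)$, the triple $(X',E',\eta')$ is obstructed.

Let $p$ and $p'$ be the projections of $X'$ onto $Y_m$ and $Y_{m'}$. Since $[\zeta_d]=d$, Lemma \ref{correct}(1) and the choice of the $\xi_{i,d}$ give
\begin{equation}\label{inter1}
(\varphi_n)_*=\Xi_n\Theta_n,\qquad\text{where}\quad\Xi_n(a,b)=(\alpha a,\ p^*b+p'^*\delta a).
\end{equation}
Let the new correspondence $\cR'$ from $X'$ to $Y_{m'}$ be the sum of two terms: restriction to a slice $Y_{m'}$, and restriction to a slice $Y_m$ followed by $\mathcal B$. Then
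\begin{equation}\label{inter2}
\Theta_{n+1}\Xi_n=(\gamma_{m,m'})_*.
\end{equation}
In particular $\Theta_{n+1}$ preserves the class of the unit. This completes the induction. Put $A=\varinjlim(A_n,\varphi_n)$.

\smallskip\noindent\emph{Step 4: real rank zero and simplicity.}
Let $f\in\cG_n$. Then $\varphi_n(f)$ is the direct sum of $\cH(f_1)$, the elements $\cK_d(f_1)\otimes1_{\zeta_d}$, and elements with finite spectrum. By Theorem \ref{cut} and Lemma \ref{correct}(3), it is within $1/n$ of an invertible self-adjoint element. By the choice of the sets $\cG_n$, the algebra $A$ has real rank zero.

A nonzero closed ideal of $A$ contains the image of a self-adjoint element $a$ of some $A_n$, where this image has norm one. After increasing $n$, there is $f\in\cG_n$ with $\|a-f\|<1/3$. Since $\|f\|>2/3$, the element $a$ is nonzero at a point of $\Phi$ or in one of the matrix summands. Each of these representations of $A_n$ occurs in the restriction of every irreducible representation of $A_{n+1}$. So $\varphi_n(a)$ is full, and $A$ is simple.

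\smallskip\noindent\emph{Step 5: the invariant and the projection.}
By \eqref{inter1} and \eqref{inter2}, the maps $\Theta_n$ induce an isomorphism $K_*(A)\to K_*(C)$ which preserves the class of the unit.

A nonzero projection over $A$ is full. So its class is represented at some stage by a pair $(a,b)$ with all $a_i>0$. Conversely, take such a pair in $K_0(A_n)$. By \eqref{inter1}, its image in $K_0(A_{n+1})$ has rank at least $3$ in every summand. Its first component is pulled back from $Y_m\times Y_{m'}$, which has dimension at most $6$. It is therefore the class of a full projection. Comparison with Step 1 proves (1).

Let $\eta\in M_\infty(A)$ be the image of $\eta_1$. All ranks of $[\eta_1]-[1_{A_1}]$ are positive, so $[\eta]>[1_A]$. If $1_A\precsim\eta$, then $1_{A_n}\precsim\eta_n$ for some $n$. This is impossible, because the triple at stage $n$ is obstructed. Hence (2) holds.

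Finally, write $[\eta]=[1_A]+[e]$ with $e$ a projection. Cancellation would give $\eta\sim1_A\oplus e$, contrary to (2). Simple unital algebras of tracial rank zero have stable rank one (see \cite[3.5]{L1}), and so have cancellation. Cancellation is preserved by stable isomorphism. The remaining assertions follow.
\end{proof}

Adding traces to the invariant does not distinguish the two algebras.

\begin{corollary}\label{elliott}
In Theorem {\rm\ref{main}}, $A$ and $C$ have isomorphic Elliott invariants, and $A\otimes\mathcal Z\cong C$. The algebra $A$ has neither stable rank one nor strict comparison, and it has no {\rm AH} decomposition with slow dimension growth.
\end{corollary}

\begin{proof}
For both algebras, every state on $K_0$ comes from a trace \cite{BR,Ha}, and projections separate traces because the real rank is zero. So the isomorphism in Theorem \ref{main}(1) extends to the tracial simplices and the pairings. Tensoring with $\mathcal Z$ preserves $K$-theory, traces and their pairing. Hence $A\otimes\mathcal Z\cong C$ by the classification theorem for $\mathcal Z$-stable algebras \cite{CGSTW}.

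Every tracial state of $A$ takes a value greater than $1$ on $\eta$, so strict comparison fails. Stable rank one would imply cancellation. Slow dimension growth would imply stable rank one \cite{BDR}.
\end{proof}

We can now say exactly when the hypothesis of Lin's theorem may be weakened to real rank zero.

\begin{corollary}
Let $C$ be a unital separable simple \CA\ in $\LBD$ which has $\TR(C)=0$ and satisfies the {\rm UCT}. Then $C$ is determined by its scaled ordered $K$-theory among the unital separable simple algebras of real rank zero in $\LBD$ if and only if $C$ is a matrix algebra.
\end{corollary}

\begin{proof}
Theorem \ref{main} deals with infinite-dimensional $C$. Conversely, let $A$ be such an algebra of real rank zero with $(K_0(A),K_0(A)_+,[1_A])\cong(\Z,\Z_+,n)$. Since $A$ is stably finite, a projection of class $1$ is minimal. By real rank zero its corner is $\C$. Simplicity then gives $A\cong M_n$.
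\end{proof}

The theorem applies to the examples which motivated \cite{L1}.

\begin{corollary}
Let $C$ be one of the following:
\begin{enumerate}
\item an infinite-dimensional {\rm UHF} algebra;
\item the crossed product by a uniquely ergodic minimal diffeomorphism of a compact manifold of positive dimension, where the range of the trace on $K_0$ is dense in $\mathbb R$;
\item a simple noncommutative torus of dimension at least two, for example an irrational rotation algebra or a simple algebra $C(\mathbb T^k)\rtimes_\theta\Z$.
\end{enumerate}
Then there is a unital simple {\rm AH}-algebra, with real rank zero and a unique tracial state, which has the Elliott invariant of $C$ and is not stably isomorphic to $C$.
\end{corollary}

\begin{proof}
These algebras have a unique tracial state and satisfy the hypotheses of Theorem \ref{main}. This is clear for (1). For (2), see \cite[3.11--3.13]{L1}. For (3), see \cite[3.14]{L1} and \cite{Ph}. Now apply Theorem \ref{main} and Corollary \ref{elliott}.
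\end{proof}

\begin{remark}
By \cite[Theorem 3.6]{L1}, a unital separable simple algebra in $\LBD$ with a unique trace, real rank zero, stable rank one and weakly unperforated $K_0$ has tracial rank zero. The last corollary shows that stable rank one cannot be omitted there, even for AH-algebras with the $K$-theory of the CAR algebra. Our proof uses compactness at each stage, and gives no bound on the dimensions of the spaces. We have not determined the stable rank of $A$. We also do not know whether a simple AH-algebra with real rank zero and stable rank one must have tracial rank zero. For approximately subhomogeneous algebras the answer is negative, by \cite{AGL1}.
\end{remark}

\end{document}
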